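# The projective Lichnerowicz–Obata conjecture in arbitrary signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the projective Lichnerowicz–Obata conjecture in every dimension and signature, both for closed and for geodesically complete pseudo-Riemannian manifolds. Unless the manifold is a quotient of the round sphere, a connected group of projective transformations acts affinely. For closed $n$-manifolds with the same exception, we show that the affine group has index at most $2n$ in the projective group. This bound is attained for every odd $n\ge 3$.

## 1. Introduction

Let $(M,g)$ be a connected smooth pseudo-Riemannian manifold of dimension $n\ge2$. Let $\mathrm{Proj}$ be the group of diffeomorphisms preserving unparametrised geodesics, and $\mathrm{Aff}$ the subgroup preserving the Levi-Civita connection. Call $g$ *round* if $g$ or $-g$ is a Riemannian metric of constant positive curvature. *Complete* means geodesically complete. A closed indefinite manifold need not be complete.

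The metrics with the same geodesics as $g$ are the non-degenerate solutions of the metrisability equation. Eastwood [E] solves this equation locally for generic three-dimensional projective structures, by confining its solutions to a pencil of symmetric tensors. The best-known global problem about the equation is the projective Lichnerowicz–Obata conjecture [KM, MM, Z]. It also reduces to a question about pencils, and the non-generic pencils have been the obstacle. We prove the conjecture.

**Theorem A.** *Suppose $M$ is closed or $g$ is complete. If $g$ is not round, then every connected Lie group acting by projective transformations acts by affine transformations.*

For closed manifolds we prove the stronger form conjectured by Zeghib [Z].

**Theorem B.** *If $M$ is closed and $g$ is not round, then $[\mathrm{Proj}:\mathrm{Aff}]\le 2n$. For every odd $n\ge3$, equality holds for some metric on the $n$-torus. For $n=3$ this metric is Lorentzian.*

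The key to the closed case is a structure theorem that involves no group action.

**Theorem C.** *Let $M$ be closed and let $L$ solve the metrisability equation (1) below. For almost every $z\in\mathbb R$ the following holds: wherever $z$ is an eigenvalue of $L$, it is algebraically simple and the eigenvalue function has non-zero differential. In particular, non-trivial Jordan blocks with non-constant eigenvalue occur on no open set.*

**Previous results.**

- For Riemannian metrics, Theorem A is due to Matveev [M1]. The bound in Theorem B is due to Zeghib [Z], and Matveev [M3] improved it to $2$.
- In any signature, the case of degree of mobility at least three was settled by Kiosak–Matveev [KM] for complete metrics with $n\ge3$. It was settled by Matveev–Mounoud [MM] and Matveev [M2] for closed manifolds.
- Closed Lorentzian surfaces were treated in [M2, Mo].
- Bolsinov, Matveev and Rosemann [BMR] proved Theorem A for closed Lorentzian manifolds. They also proved it for closed manifolds of any signature, assuming that Jordan blocks with non-constant eigenvalues are absent. They identified the exclusion of these blocks as the missing step.

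Theorem C supplies that step. To my knowledge, the complete case of Theorem A, and the finiteness in Theorem B for $n\ge3$, were open even in Lorentzian signature. We do not settle Zeghib's further question of whether $[\mathrm{Proj}:\mathrm{Aff}]$ is finite for complete non-compact indefinite manifolds.

## 2. The metrisability equation

Extend $g$ complex-bilinearly. Write $(X\otimes Y)Z=g(Y,Z)X$ and $X\odot Y=X\otimes Y+Y\otimes X$. Let $\mathcal S$ be the space of self-adjoint endomorphism fields $L$ satisfying
$$\nabla_XL=X\odot\Lambda,\qquad \Lambda=\tfrac12\operatorname{grad}\operatorname{tr}L. \tag{1}$$
Its dimension is the *degree of mobility*. Put $\lambda=g(\Lambda,\cdot)$ and $H=\nabla\Lambda$. The endomorphism $H$ is self-adjoint.

### 2.1 Quoted results

**(Q1)** (Sinjukov; see [EM, BM].) Let $\sigma=g^{-1}|\det g|^{1/(n+1)}$. The weighted tensors $L\sigma$, $L\in\mathcal S$, are the solutions of the projectively invariant metrisability equation, so $\mathrm{Proj}$ acts linearly on them. An invertible $L$ corresponds to the metric $|\det L|^{-1}g(L^{-1}\cdot,\cdot)$. This metric has the same connection as $g$ exactly when $\operatorname{tr}L$ is constant. The equation prolongs to a linear connection. Hence $\dim\mathcal S<\infty$, a solution vanishing on an open set is zero, and solutions are analytic wherever $g$ is.

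**(Q2)** [M1, Z, M3] Theorem A and the bound in Theorem B hold for definite $g$.

**(Q3)** [KM, MM, M2] Suppose $g$ is indefinite and $\dim\mathcal S\ge3$. If $M$ is closed, or if $g$ is complete and $n\ge3$, then $\mathrm{Proj}=\mathrm{Aff}$.

**(Q4)** [BM, Theorem 1.12; BKM] If $M$ is closed, the non-real eigenvalues of $L\in\mathcal S$ and their algebraic multiplicities are constant.

**(Q5)** (Bronshtein; see [PR].) If a monic polynomial with smooth coefficients has only real roots, its ordered roots are locally Lipschitz functions of the parameters.

**(Q6)** [BMP] If $n=2$ and some $L\in\mathcal S$ has non-real eigenvalues at $p$, then near $p$ the metric has the complex Liouville form. In particular it is real analytic in suitable coordinates.

### 2.2 Identities

Fix $L\in\mathcal S$. Along a geodesic with velocity $\xi$, identify tangent spaces by parallel transport. Then (1) gives
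$$L(t)=L(0)+\xi\odot y(t),\qquad y(t)=\int_0^t\Lambda. \tag{2}$$
Differentiating (1) gives $[R(X,Y),L]=Y\odot HX-X\odot HY$. Multiplying by $L$ and taking the trace yields $[H,L]=0$. Evaluating the associated quadratic forms on a complex vector $e$ yields, for any $z\in\mathbb C$,
$$g\big(R(X,Y)e,(z-L)e\big)=g(Y,e)\,g(HX,e)-g(X,e)\,g(HY,e). \tag{3}$$

Put
$$\chi(w)=\det(w-L),\qquad K_w=\operatorname{adj}(w-L),\qquad P_\xi(w)=g(K_w\xi,\xi).$$
Primes on polynomials denote derivatives in $w$. For fixed $w$, equation (1) gives
$$d\chi(w)=-2g(K_w\Lambda,\cdot). \tag{4}$$
For $Y=(w-L)X$ it gives
$$Y\chi(w)=-2\lambda(X)\chi(w),\qquad \nabla_YK_w=-2\lambda(X)K_w+X\odot K_w\Lambda. \tag{5}$$
To check (5), differentiate $K_w=\chi(w)(w-L)^{-1}$ and extend to all $w$ by continuity. The first identity in (5) is a standard property of Nijenhuis operators [BKM]. The second shows that $P_\xi$ is constant along geodesics. These are the integrals of Matveev and Topalov [MT].

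Let $E_z$ be the generalised eigenspace of $z$, and $X_z$ the component of a vector $X$ in it. Suppose $\rho$ is a smooth eigenvalue of constant multiplicity $k$. Dividing (4) by $\chi$ and comparing poles gives
$$(L-\rho)\Lambda_\rho=0,\qquad 2\Lambda_\rho=k\operatorname{grad}\rho. \tag{6}$$
If $\rho$ is simple, $K_\rho$ is $\chi'(\rho)$ times the projection onto $E_\rho$. Hence
$$F:=4P_\Lambda(\rho)=\chi'(\rho)\,g(\operatorname{grad}\rho,\operatorname{grad}\rho),\qquad \big(\chi'(\rho)\,d\rho(\xi)\big)^2=F\,P_\xi(\rho). \tag{7}$$
By (5) and $[H,L]=0$ we have $YP_\Lambda(w)=2\chi(w)g(HX,\Lambda)$. Thus $dF$ vanishes on $\operatorname{im}(\rho-L)$.

### 2.3 Three lemmas

**Lemma 1.** *Suppose $Le=ze$ and $g(e,\xi)=\lambda(e)=0$ at the initial point of a geodesic with velocity $\xi$. Then the parallel transport of $e$ satisfies these equations along the whole geodesic. Consequently, if $\lambda$ vanishes on a two-dimensional subspace of $\ker(L-z)$ at $p$, then $z$ is an eigenvalue throughout a neighbourhood of $p$.*

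*Proof.* Assume $e\neq0$ and put $b=g(y,e)$. Then $(L-z)e=b\xi$, $\dot b=\lambda(e)$ and $\ddot b=g(H\xi,e)$. Apply (3) with $X=\xi$ and a parallel $Y$ with $g(Y,e)=1$. This gives $\ddot b=-g(R(\xi,Y)e,\xi)\,b$. Since $b(0)=\dot b(0)=0$, we get $b\equiv0$. For the last claim, the subspace contains a non-zero vector orthogonal to any given $\xi$. ∎

**Lemma 2.** *(a) If the velocity $\xi$ of a geodesic is initially a null eigenvector with eigenvalue $z$, then it remains an eigenvector, with eigenvalue $z+t\lambda(\xi(0))$.*

*(b) Suppose $g$ is complete and some $w_0\in\mathbb R$ is nowhere an eigenvalue. Then $\lambda(e)=0$ for every null eigenvector $e$ that is real or has a non-real eigenvalue.*

*Proof.* By (2), $L\xi=(z+g(y,\xi))\xi$. By (3), $g(H\xi,\xi)=0$. This proves (a), and hence (b) for real $e$.

Now let $z\notin\mathbb R$ and suppose $\lambda(e)\ne0$. The real plane $N$ with complexification $\operatorname{span}(e,\bar e)$ is totally null. Follow the geodesic with initial velocity $\xi=ce+\bar c\bar e$. By (2), $N$ remains $L$-invariant. While $L|_N$ has non-real eigenvalues, $N\otimes\mathbb C$ is spanned by eigenvectors orthogonal to $\xi$. Then (3) gives $g(H\xi,N)=0$, so $\lambda|_N$ is constant. During that time the characteristic polynomial of $L|_N$ is
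$$(w-z)(w-\bar z)-t\big[c\lambda(e)(w-\bar z)+\bar c\lambda(\bar e)(w-z)\big].$$
The bracket can be any real polynomial of degree at most one. Choose $c$ so that the whole expression is $(1-t)(w-z)(w-\bar z)+t(w-w_0)^2$. This has no real root for $0\le t<1$, so the formula holds up to $t=1$. There $w_0$ is an eigenvalue, a contradiction. ∎

For a simple eigenvalue $\rho\in(0,1)$ put
$$G=\frac{g(\operatorname{grad}\rho,\operatorname{grad}\rho)}{\rho(1-\rho)}.$$

**Lemma 3.** *Suppose all eigenvalues of $L$ lie in $[0,1]$ everywhere. Let $O$ be an open set on which exactly one eigenvalue $\rho$, counted with multiplicity, lies in $(0,1)$. Suppose $x_j\in O$ converges in $M$, $\rho(x_j)\to i\in\{0,1\}$, and $G(x_j)=G_0\ne0$. Then $G_0g$ is positive definite on $E_i(x_j)$ for large $j$.*

*Proof.* Replacing $L$ by $1-L$ if necessary, take $i=0$. On $O$ we have $2\Lambda=\operatorname{grad}\rho$ and $L\Lambda=\rho\Lambda$. Differentiating the latter along $X\in E_0$ gives $(\rho-L)HX=g(\Lambda,\Lambda)X$. So $2H$ preserves $E_0$, and its only eigenvalue there is $G(1-\rho)/2$.

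Near $x=\lim x_j$, let $\tau$ be the sum of the eigenvalues close to $0$. This function is smooth and non-negative, it vanishes at $x$, and it equals $\rho$ near $x_j$. Thus $T=\nabla\operatorname{grad}\tau$ equals $2H$ at $x_j$, and $g(T\cdot,\cdot)\ge0$ at $x$.

On the generalised $G_0/2$-eigenspace of $T(x)$, the form $g(T\cdot,\cdot)$ is non-degenerate, hence positive definite. Since $T$ is self-adjoint for this form, $T=G_0/2$ there. So $G_0g$ is positive definite on that space. The same then holds for the nearby spectral subspace of $T(x_j)$, which contains $E_0(x_j)$. ∎

## 3. Proof of Theorem C

Regard $\chi$ as a function on $\mathbb R\times M$, and write $\chi_z$ for its restriction to $w=z$.

**Step 1: choice of $z$.** Suppose $z\in\mathbb R$ has algebraic multiplicity $r\ge1$ at $p$. By (Q4) and (Q5), the real eigenvalues are Lipschitz. Hence $\chi$ vanishes at $(z,p)$ to order exactly $r$. Its leading Taylor form $B(\delta w,\delta x)$ has a non-zero coefficient of $\delta w^r$.

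Fix a countable atlas of $M$. For each finite family of partial derivatives of $\chi$ in a chart, the points where they vanish and have independent differentials form a submanifold of $\mathbb R\times M$. By Sard's theorem, almost every $z$ is a regular value of $w$ on all these submanifolds. Fix such a $z$.

At $(z,p)$, take a maximal family of derivatives of order $r-1$ with independent differentials. The tangent space of the corresponding submanifold is the common kernel of all derivatives of $B$ of order $r-1$. So $B$ is invariant under translation by this space. By the choice of $z$, the space contains a vector $(1,X_0)$. Thus
$$B(\delta w,\delta x)=B_0(\delta x-\delta w\,X_0),\qquad B_0=B(0,\cdot)\neq0.$$
In particular $\chi_z$ vanishes at $p$ to order exactly $r$, and $z$ is not an eigenvalue on any open set.

**Step 2: the leading form is a power.** We claim that there are a covector $\alpha\ne0$ and numbers $\psi\ne0$, $\kappa$ such that
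$$B=\pm(\psi\,\delta w+\alpha)^r,\qquad g(K_z\cdot,\cdot)=\kappa\,\alpha^2\quad\text{at }p. \tag{8}$$
By Step 1, the first equation follows once $B_0=\pm\alpha^r$. Let $V=\ker(z-L)$ at $p$.

If $\dim V=1$, then $K_z\neq0$ and its kernel is the hyperplane $\operatorname{im}(z-L)$. The terms of degree $r-1$ in the first identity of (5) show that $B_0$ is invariant under translations in this hyperplane. This gives (8) with $\kappa\ne0$.

If $\dim V\ge2$, Lemma 1 forces $\dim V=2$ and $\lambda|_V\ne0$. Use normal coordinates $x$ at $p$ and a radially parallel frame. By (2), $L(x)=L(p)+x\odot y(x)$, where $y$ is smooth and $y(0)=\Lambda(p)$. We are perturbing a matrix of corank two by a matrix of rank at most two. The determinant is therefore a non-zero constant times the determinant of the perturbation restricted to $V$ as a bilinear form. For a basis $e_1,e_2$ of $V$ this gives
$$\chi_z=Cb^2,\qquad b=g(x,e_1)g(y,e_2)-g(x,e_2)g(y,e_1),\qquad C\ne0.$$
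Since $\lambda|_V\ne0$, we have $db\ne0$ at $p$. So $r=2$, and (8) holds with $\kappa=0$.

In this second case there are nearby points with $r=2$ and $\kappa\ne0$. Indeed, $\Lambda$ is tangent to $\{b=0\}$ at $p$. Also $\nabla_\Lambda K_z\ne0$, because it is a non-zero multiple of the $2\times2$ adjugate of the form $\lambda^2|_V$.

**Step 3: a maximum principle.** Now let $r$ be the largest multiplicity of $z$ on $M$, and suppose $r\ge2$. The set $S$ where it is attained is compact. The form $\ell=\psi\,\delta w+\alpha$ in (8) is determined up to sign. So
$$U=\kappa\,\psi^{2-2r}$$
is a continuous function on $S$. By Step 2 it is not identically zero.

Let $X$ be a vector field on $M$, and regard $Y=(w-L)X$ as a vector field on $\mathbb R\times M$. By (5), its flow multiplies $\chi$ by a positive function. Hence the flow preserves $\{z\}\times S$. Along its trajectories in this set, $\mathcal L_Y\ell=-\frac2r\lambda(X)\ell$. Since $[Y,\partial_w]=-X$, this means
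$$\mathcal L_Y\alpha=-\tfrac2r\lambda(X)\alpha,\qquad Y\psi=-\tfrac2r\lambda(X)\psi-\alpha(X).$$

On $S$ we have $d\chi_z=0$, so $K_z\Lambda=0$ by (4). Then (5) and (1) give
$$\nabla_YK_z=-2\lambda(X)K_z,\qquad K_z\nabla_ZY=-\lambda(X)K_zZ.$$
Therefore $\mathcal L_Y\big(g(K_z\cdot,\cdot)\big)=-4\lambda(X)\,g(K_z\cdot,\cdot)$, and so $Y\kappa=(\frac4r-4)\lambda(X)\kappa$. In $YU$ the terms containing $\lambda(X)$ cancel:
$$YU=(2r-2)\,\frac{\alpha(X)}{\psi}\,U.$$
At a maximum of $|U|$ on $S$, choose $X$ with $\alpha(X)\ne0$. Then $YU\ne0$, a contradiction.

So $z$ is simple wherever it is an eigenvalue, and $d\chi_z\ne0$ there by Step 1. The last sentence of the theorem follows from this and (Q4). ∎

## 4. Proof of Theorem B

### 4.1 The bound

By (Q2) and (Q3), we may assume that $g$ is indefinite and $\mathcal S=\operatorname{span}(\mathrm{Id},L)$, with $\operatorname{tr}L$ non-constant. We first reduce to a hyperbolic element, following Zeghib [Z].

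Each $\phi\in\mathrm{Proj}$ acts linearly on $\operatorname{span}(\sigma,L\sigma)$. Hence $\phi^*L=\mu_\phi(L)$ for a real Möbius transformation $\mu_\phi$. The kernel of the homomorphism $\phi\mapsto\mu_\phi$ lies in $\mathrm{Aff}$. It suffices to show that its image $\Gamma$ has at most $2n$ elements.

The group $\Gamma$ preserves $\Sigma=\bigcup_x\operatorname{spec}L(x)$. By (Q4), $\Sigma$ consists of finitely many points and $k$ disjoint compact intervals, where $1\le k\le n$. The orientation-preserving subgroup of $\Gamma$ permutes these intervals cyclically in $\mathbb{RP}^1$.

Suppose $|\Gamma|>2n$. Then some orientation-preserving $\mu_\phi\ne\mathrm{id}$ fixes all the endpoints. So $k=1$ and $\mu_\phi$ is hyperbolic. Its only periodic points are the two endpoints, so $\Sigma$ has no isolated points. After an affine change of $L$ we have $\Sigma=[0,1]$. Replacing $\phi$ by $\phi^2$, we get
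$$\phi^*(L\sigma)=aL\sigma,\qquad \phi^*((1-L)\sigma)=b(1-L)\sigma,\qquad a,b>0,\quad a\ne b.$$
For $j\in\mathbb Z$ put $D_j=a^jL+b^j(1-L)$. By (Q1),
$$(\phi^j)^*L=a^jLD_j^{-1},\qquad (\phi^j)^*g=(\det D_j)^{-1}g(D_j^{-1}\cdot,\cdot). \tag{9}$$

By Theorem C, there is a non-empty open set on which $L$ has a simple eigenvalue $\rho\in(0,1)$ with $d\rho\ne0$. There $\operatorname{grad}\rho$ spans the non-degenerate line $E_\rho$, so $G\ne0$. Take $x$ in this set and put $x_j=\phi^j(x)$.

The corresponding eigenvalue at $x_j$ is $\rho_j=a^j\rho/d_j$, where $d_j=a^j\rho+b^j(1-\rho)$. It satisfies
$$\frac{d\rho_j}{d\rho}=\frac{(ab)^j}{d_j^2}=\frac{\rho_j(1-\rho_j)}{\rho(1-\rho)}.$$
So (9) gives
$$G(x_j)=G(x)\,(ab)^j\,\frac{\det D_j}{d_j}=G(x)\,(ab)^j\prod_\nu\big(a^j\nu+b^j(1-\nu)\big), \tag{10}$$
where $\nu$ runs over the other $n-1$ eigenvalues at $x$.

Apply (Q5) to $\chi(w^2)$ and $\pm\chi(1-w^2)$. For each ordered eigenvalue $\rho$, the functions $\sqrt\rho$ and $\sqrt{1-\rho}$ are then Lipschitz on $M$, with respect to an auxiliary Riemannian metric. Hence $G(x_j)$ is bounded.

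The factor multiplying $G(x)$ in (10) is a sum of exponentials in $j$ with positive coefficients. It is bounded on $\mathbb Z$, so it is identically $1$. Thus every $\nu$ is $0$ or $1$, and $G(x_j)=G(x)$. This holds for all $x$ in our open set.

As $j\to\pm\infty$, $\rho_j$ tends to $0$ in one direction and to $1$ in the other. Apply Lemma 3 to convergent subsequences. For each $i\in\{0,1\}$ we find $j$ such that $G(x)g$ is positive definite on $E_i(x_j)$. The map $d\phi^j$ takes $E_i(x)$ to $E_i(x_j)$. It preserves the signature by (9), since $D_j$ has positive eigenvalues.

So $G(x)g$ is positive definite on each summand of the orthogonal splitting $T_xM=E_0\oplus E_\rho\oplus E_1$. This contradicts indefiniteness. ∎

The closed case of Theorem A follows, because $\mathbb R$ has no proper subgroup of finite index.

### 4.2 Sharpness

Let $n\ge3$ be odd and $0<\varepsilon<\pi/4n$. On $(\mathbb R/2\pi\mathbb Z)^n$ put $\theta_i=\pi i/n+\varepsilon\sin x_i$. For $a\in\pm\frac{\pi}{4n}+\frac\pi n\mathbb Z$ define
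$$g_a=\frac1{\prod_j\sin(\theta_j-a)}\sum_{i=1}^n\frac{\prod_{j\ne i}\sin(\theta_i-\theta_j)}{\sin(\theta_i-a)}\,dx_i^2 .$$
With $\rho_i=\cot(\theta_i-a)$, this equals
$$\sum_i\sin^{n-3}(\theta_i-a)\prod_{j\ne i}(\rho_i-\rho_j)\,dx_i^2.$$
This is Levi-Civita's normal form, so $L=\operatorname{diag}(\rho_i)$ solves (1) for $g_a$ (see [BM]).

We have $g_{a'}=(\det D)^{-1}g_a(D^{-1}\cdot,\cdot)$ with $D=\cos(a-a')+\sin(a-a')L$. Thus the $2n$ values of $a$ modulo $\pi$ give metrics with the same geodesics and pairwise different connections.

Since $n$ is odd, the formula for $g_a$ is unchanged when $\pi$ is added to one $\theta_i$. Read indices modulo $n$. The map $(x_i)\mapsto(x_{i+1})$ pulls $g_a$ back to $g_{a+\pi/n}$, and $(x_i)\mapsto(-x_{-i})$ pulls it back to $g_{-a}$. Hence the index is at least $2n$. The signs of the diagonal entries of $g_a$ alternate, so $g_a$ is Lorentzian for $n=3$. ∎

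## 5. Complete metrics with an invariant pencil

Theorem C fails for complete metrics. For example, on the plane with $g=2\,dx\,dy$, the tensor $L=y\,\mathrm{Id}+2x\,\partial_x\otimes\partial_x$ solves (1). We use geodesics instead to move the eigenvalues into impossible positions.

Let $g$ be complete and indefinite. Suppose $\phi_t$ is a one-parameter group of projective transformations, not all affine, with generator $v$. Write $\phi_t^*\sigma=L_t\sigma$, and let $W\subset\mathcal S$ be the span of the $L_t$. Then $\dim W\ge2$. Equality holds for $n\ge3$ by (Q3), and for $n=2$ by Proposition 7 below. In view of (Q2), Theorem A will follow once we derive a contradiction from $\dim W=2$.

### 5.1 Equations for the flow

Define $L$ by $\mathcal L_v\sigma=-L\sigma$. Then $W=\operatorname{span}(\mathrm{Id},L)$ and $\Lambda\not\equiv0$. Invariance of $W\sigma$ gives the classical Fubini–Solodovnikov equations (compare [M1, BMR])
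$$\mathcal L_vL=q(L),\qquad \mathcal L_vg=g\big((L+\operatorname{tr}L)\cdot,\cdot\big),\qquad q(w)=w^2+c_1w+c_0, \tag{11}$$
with real constants $c_0,c_1$. By (1), the first equation reads
$$v\odot\Lambda-[\nabla v,L]=q(L). \tag{12}$$
Taking the trace against $f(L)$, for any polynomial $f$, gives
$$2g(f(L)\Lambda,v)=\operatorname{tr}\big(f(L)q(L)\big). \tag{13}$$

Call $z\in\mathbb C$ *moving* if $q(z)\ne0$. Along an orbit of $v$, each eigenvalue solves $\dot w=q(w)$ for all time. This has two consequences.

- No moving number is an eigenvalue throughout an open set.
- Every real eigenvalue lies in the convex hull of the real roots of $q$, since other real solutions blow up.

Fix a real $w_0$ outside this convex hull. It is nowhere an eigenvalue, so Lemma 2(b) applies.

Let $\rho$ be a simple moving eigenvalue. Then $v\rho=q(\rho)\ne0$, so $F\ne0$. By (11), the logarithmic derivatives along $v$ of the two factors of $F$ in (7) are $\sum_\nu(\rho+\nu+c_1)$, summed over the other eigenvalues, and $2q'(\rho)-\rho-\operatorname{tr}L$. Their sum is $(n+1)(\rho+c_1)$. Since $dF$ vanishes on $\operatorname{im}(\rho-L)=\ker d\rho$, we obtain
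$$\frac{dF}{F}=\frac{(n+1)(\rho+c_1)}{q(\rho)}\,d\rho. \tag{14}$$

### 5.2 Good points

Call a point *good* if $\Lambda$ is a sum of eigenvectors with moving eigenvalues there. On a dense open set the multiplicities are locally constant, and each eigenvalue is locally either moving or constant. By (6), good points are dense.

**Lemma 4.** *Let $z$ be a moving eigenvalue of multiplicity $k$ at a good point $p$. Then $\ker(L-z)=\mathbb C\Lambda_z$, $g(\Lambda_z,v)\ne0$ and $P_v(z)\ne0$. Moreover, $z$ extends near $p$ to a smooth eigenvalue of constant multiplicity $k$.*

*Proof.* By (13), $2g(\Lambda_z,v)=kq(z)\ne0$. Evaluating (12) as a quadratic form on the eigenvector $\Lambda_z$ gives $(k-1)g(\Lambda_z,\Lambda_z)=0$. So $\Lambda_z$ is null if $k\ge2$.

Suppose $V=\ker(L-z)$ has dimension at least two. By Lemma 1 there is $e\in V$, real if $z$ is real, with $\lambda(e)=g(\Lambda_z,e)\ne0$. Adding a multiple of $\Lambda_z$ makes $e$ null without changing $\lambda(e)$. This contradicts Lemma 2(b). So $V=\mathbb C\Lambda_z$, the tensor $K_z$ is a non-zero multiple of $\Lambda_z\otimes\Lambda_z$, and $P_v(z)\ne0$.

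Extend $E_z$ to a spectral subbundle $\mathcal E$ near $p$, and put $A=L|_{\mathcal E}$. At $p$, $A$ is a single Jordan block and $v\notin\Lambda_z^\perp=\operatorname{im}(L-z)$. So the component $v_{\mathcal E}$ is a cyclic vector for $A$ at $p$, and hence nearby.

Along any curve from $p$, write the $\mathcal E$-component of the velocity as $f_t(A)v_{\mathcal E}$, where $f_t$ is a polynomial depending smoothly on $t$. By (1) and (13),
$$\tfrac{d}{dt}\operatorname{tr}A^j=j\operatorname{tr}\big(A^{j-1}f_t(A)q(A)\big),\qquad j=1,\dots,k.$$
By Newton's identities this is a closed system of ordinary differential equations. It is solved by $\operatorname{tr}A^j=k\rho^j$, where $\dot\rho=f_t(\rho)q(\rho)$ and $\rho(0)=z$. By uniqueness, $A$ has a single eigenvalue near $p$. ∎

At a good point, call the simple moving eigenvalues $\rho_1,\dots,\rho_l$ *free*, and write
$$\chi(w)=\chi_0(w)\prod_{i=1}^l(w-\rho_i).$$
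Call a real vector *admissible* if it is orthogonal to $E_z$ for each root $z$ of $q$, and to $\Lambda_z$ for each multiple moving eigenvalue $z$.

**Lemma 5.** *Let a geodesic start at a good point with admissible velocity. Then its points remain good, its velocity remains admissible and $\chi_0$ remains unchanged, for as long as the free eigenvalues stay distinct and avoid the roots of $q\chi_0$.*

*Proof.* Under the stated proviso the spectral projections are continuous, so these properties are closed in time. We show that they are open.

Let $\Pi$ be the local smooth spectral projection extending the projection onto $\bigoplus_{q(z)=0}E_z$. Its derivative $\dot\Pi$ is linear in the off-diagonal blocks of $\dot L=\xi\odot\Lambda$. Hence $\dot\Pi=O(|\Pi\xi|+|\Pi\Lambda|)$. Since $H$ commutes with $\Pi$,
$$\tfrac d{dt}(\Pi\xi)=\dot\Pi\xi,\qquad \tfrac d{dt}(\Pi\Lambda)=\dot\Pi\Lambda+H\Pi\xi.$$
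By Gronwall's inequality, $\Pi\xi$ and $\Pi\Lambda$ remain zero. The eigenvalues on $\operatorname{im}\Pi$ therefore remain constant.

Let $z$ be a multiple moving eigenvalue. Lemma 1 applies to the null vector $e=\Lambda_z$. So $z$ remains an eigenvalue, with an eigenvector orthogonal to $\xi$. By Lemma 4 and (6), its multiplicity is unchanged and $\Lambda_z$ still spans its eigenspace. ∎

### 5.3 Steering the free eigenvalues

Fix a good point $p$. A *state* is a tuple $(\rho_1,\dots,\rho_l)$ of distinct numbers, none a root of $q\chi_0$, with the same pattern of real entries and conjugate pairs as at $p$. States form a real $l$-manifold.

Let $\Omega$ be a connected, simply connected open set of states containing the state of $p$. Integrating (14) from the values at $p$ defines nowhere vanishing functions $F_i$ on $\Omega$. Call a state *attained* if it occurs at a good point with the same $\chi_0$ and with these values of the $F_i$.

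Let $P$ be a real polynomial of degree less than $n$ that is divisible by $\chi_0$. Consider the system
$$\dot\rho_i=\frac{\sqrt{F_i\,P(\rho_i)}}{\chi'(\rho_i)},\qquad i=1,\dots,l. \tag{15}$$
We use it only where all radicands are non-zero, and positive for the real $\rho_i$. The square roots are chosen continuously and compatibly with conjugation.

**Lemma 6.** *A solution of (15) in $\Omega$ through an attained state consists of attained states, and is traced by an affinely parametrised geodesic. Every state in $\Omega$ is attained.*

*Proof.* At a point realising the initial state, take the real vector $\xi\in\bigoplus E_{\rho_i}$ with $d\rho_i(\xi)=\dot\rho_i$. It is admissible. The polynomial $P_\xi$ is divisible by $\chi_0$ and, by (7), agrees with $P$ at each $\rho_i$. So $P_\xi=P$.

This polynomial is constant along the geodesic with initial velocity $\xi$. By Lemma 5, (7) and (14), the free eigenvalues along that geodesic solve (15). Uniqueness of solutions proves the first claim.

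At any state, interpolation of the values $P(\rho_i)$ realises every velocity whose components are all non-zero. So the vector fields (15) span each tangent space. Composing their local flows joins any state to all nearby states, and these paths can be reversed. Hence the attained set and its complement in $\Omega$ are both open. ∎

### 5.4 Moving eigenvalues at good points are simple

Suppose $z$ is a moving eigenvalue of multiplicity $k\ge2$ at a good point, and let $\rho$ be its smooth extension. Put
$$c=\frac{\chi^{(k)}(\rho)}{k!},\qquad U=\frac{P_v(\rho)}{c^2}.$$
By Lemma 4, $U$ does not vanish at good points. We shall reach a good point where it does.

Lemma 4, (6) and $v\rho=q(\rho)$ give
$$K_z\Lambda=0,\qquad g(K_z\cdot,\cdot)=\frac{Uc^2}{q(z)^2}\,d\rho^2. \tag{16}$$
Let $Y=(z-L)X$, so that $d\rho(Y)=0$. By (12) and (16),
$$g(K_zv,\nabla_Yv)=-g(K_zv,[\nabla v,L]X)=P_v(z)\big(d\rho(X)-\lambda(X)\big).$$
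Together with (5), this gives $Y\log P_v(\rho)=2\,d\rho(X)-4\lambda(X)$. Factoring $(w-\rho)^k$ out of the first identity in (5) gives $Y\log c=k\,d\rho(X)-2\lambda(X)$. Hence
$$dU\big((z-L)X\big)=2(1-k)\,U\,d\rho(X). \tag{17}$$
Every admissible vector has the form $(z-L)X$, with $X$ possibly complex.

**The case $k=2$.** Let $e$ be a multiple of $\Lambda_z$, real if $z$ is real. Take $\xi=e$ for real $z$, and $\xi=e+\bar e$ otherwise. By Lemma 1, the parallel transport of $e$ along the geodesic remains an eigenvector with $\lambda(e)=0$. By (4), $\chi$ is constant along the geodesic. By Lemma 5, all its points are good.

Equation (11) gives $g(\nabla_ev,e)=0$. For non-real $z$, equation (12) gives $(\bar z-z)g(\nabla_{\bar e}v,e)=0$. So $g(v,e)$ is constant along the geodesic.

Write $\xi=(z-L)X$. The operator $K_z$ equals $c(L-z)$ on $E_z$ and vanishes on the other generalised eigenspaces. So $K_zX=-ce$. By (16) and (17),
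$$\dot U=2q(z)\,g(v,e)/c,$$
which is constant. Scale $e$ so that this constant is $-U(0)$. Then $U(1)=0$, a contradiction.

**The case $k\ge3$.** Write $U=\epsilon(k-1)^2q(z)^2s^2$. For real $z$ take $\epsilon=\operatorname{sign}U(p)$ and $s\in\mathbb R$. Otherwise take $\epsilon=1$ and $s\in\mathbb C$.

For admissible $\xi=(z-L)X$ we have $P_\xi(w)\equiv(w-z)^2P_X(w)$ modulo $\chi$. Since $k\ge3$, this gives $\frac12P_\xi''(z)=P_X(z)$. By (16) and (17), along a geodesic with admissible velocity and $P_\xi=P$,
$$\dot s=\frac{\sqrt{\epsilon P''(z)/2}}{c} \tag{18}$$
for a suitable square root. Here $c$ is a non-vanishing function of the state $(\rho_i)$, and the right side does not involve $s$.

Now repeat the proof of Lemma 6 with $s$ adjoined to the state and (18) adjoined to (15). Let $s$ range over all of $\mathbb R$ or $\mathbb C$. An extended state is attained if, in addition, $U$ has the value prescribed by $s$. We impose on the radicand of (18) the same conditions as in (15). In the divisibility condition on $P$, lower the exponents of $w-z$ and $w-\bar z$ from $k$ to $2$.

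The values $P(\rho_i)$ and $P''(z)$ can then be prescribed independently, subject to conjugation. So the vector fields again span. It remains to realise $P$ by an admissible vector at an attained state. Choose a polynomial $f$ with
$$f(w)^2\equiv\frac{P(w)}{(w-z)^2P_{v_z}(w)}\pmod{(w-z)^{k-2}}.$$
The right side is non-zero at $z$, and positive there if $z$ is real. So $f$ exists, and can be taken real if $z$ is real.

Add $(z-L)f(L)v_z$ to the vector used in Lemma 6, together with its conjugate if $z\notin\mathbb R$. The resulting $\xi$ is admissible and satisfies $P_\xi\equiv P$ modulo $\chi$. Hence $P_\xi=P$. The sign of $f$ selects the sign in (18).

Thus every extended state is attained, including those with $s=0$. This contradicts $U\ne0$.

### 5.5 All eigenvalues are real

Suppose $\rho_1=\bar\rho_2$ is free at a good point $p$, with $\operatorname{Im}\rho_1>0$. Choose a simply connected domain in the upper half-plane containing $\rho_1(p)$ and a small half-disc centred at $w_0$. Choose it so that its closure avoids the other eigenvalues at $p$ and the roots of $q$. Form $\Omega$ by letting $\rho_1$ range over this domain and keeping $\rho_3,\dots,\rho_l$ near their initial values.

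By (14), $F_1$ extends holomorphically across $w_0$ without vanishing. Choose $P$ with allowed values at $\rho_3(p),\dots,\rho_l(p)$, and with $F_1(w_0)P(w_0)\notin(-\infty,0]$.

We have $\chi'(\rho_1)=2i\,u\operatorname{Im}\rho_1$, where $u$ is smooth, and is real and non-zero at $\rho_1=w_0$. Multiply the vector field (15) by $\operatorname{Im}\rho_1$. The product extends smoothly across the boundary state $(w_0,w_0,\rho_3(p),\dots)$, and is transverse to $\{\operatorname{Im}\rho_1=0\}$ there.

So a solution of (15) in $\Omega$ reaches this boundary state in finite time. By Lemma 6 and completeness, $w_0$ is an eigenvalue somewhere. This is a contradiction.

By density of good points, all moving eigenvalues on $M$ are real. Some exist, because $\Lambda\not\equiv0$. Hence $q$ has two distinct real roots, and every eigenvalue lies in the closed interval between them.

### 5.6 There is at most one moving eigenvalue

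Suppose $\rho_1<\rho_2$ are adjacent free eigenvalues at a good point $p$. Fix $z$ strictly between them. Form $\Omega$ by letting $\rho_1$ range up to $z$ and $\rho_2$ down to $z$, with the others near their initial values. The functions $F_1,F_2$ extend smoothly across $z$ without vanishing. Give $P$ allowed values at the other $\rho_i(p)$, and multiply (15) by $\rho_2-\rho_1$.

- If $F_1F_2>0$, choose $F_1P(z)>0$. The rescaled field is smooth at $\rho_1=\rho_2=z$. For suitable signs it has $\dot\rho_1>0>\dot\rho_2$.
- If $F_1F_2<0$, choose $P(z)=0$ and $F_2P'(z)>0$. Substitute $\rho_1=z-u_1^2$ and $\rho_2=z+u_2^2$. The rescaled field is smooth at $u_1=u_2=0$. For suitable signs it has $\dot u_1,\dot u_2<0$.

Each case imposes at most $l$ interpolation conditions on $P/\chi_0$, so such a $P$ exists. In both cases a solution of (15) in $\Omega$ reaches $\rho_1=\rho_2=z$ in finite time.

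At the endpoint of the corresponding geodesic, $z$ is a double root of $\chi$, and $4P_\Lambda(z)=F_1(z)\ne0$. So $K_z\Lambda\ne0$, and $d\chi(z)\ne0$ by (4). The discriminant of the local quadratic factor of $\chi$ therefore vanishes there with non-zero differential. It is negative at some nearby points, which contradicts §5.5.

By density, every point of $M$ has at most one moving eigenvalue, counted with multiplicity.

### 5.7 The metric is definite

Make an affine change of $L$ taking the roots of $q$ to $0$ and $1$. This multiplies $F$ by a constant. The set $O$ where $L$ has an eigenvalue $\rho\in(0,1)$ is open and non-empty. Fix a good point in it. There $\chi_0=w^{m_0}(w-1)^{m_1}$ with $m_0+m_1=n-1$.

Take $\Omega=(0,1)$. The two residues in (14) sum to $n+1$. So $F=C\rho^{\alpha_0}(1-\rho)^{\alpha_1}$ with $\alpha_0+\alpha_1=n+1$. Lemma 6 with $P=\pm\chi_0$ gives a geodesic along which $\rho$ runs through all of $(0,1)$. By (7), along this geodesic
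$$\dot\rho^2=|G|\,\rho(1-\rho),\qquad G=G_0\Big(\frac{\rho}{1-\rho}\Big)^{\kappa}$$
for constants $G_0\ne0$ and $\kappa$.

Replacing $L$ by $1-L$ if necessary, assume $\kappa\le0$. Then $\rho$ reaches $0$ in finite time. Just before that time, $\rho$ equals the sum $\tau$ of the eigenvalues near $0$. The function $\tau$ is smooth and non-negative on both sides of that time, so $\dot\tau^2\le C'\tau$ locally. This forces $\kappa=0$.

So $G=G_0$, and the geodesic reaches both $\rho=0$ and $\rho=1$ in finite time. By Lemma 3, $G_0g$ is positive definite on $E_0$ near one end and on $E_1$ near the other. The signatures of these bundles are constant in between, and $G_0g$ is positive on $E_\rho$. So $g$ is definite. This is the required contradiction. ∎

## 6. Complete Lorentzian surfaces

The result (Q3) does not cover complete surfaces. We keep the notation $\phi_t,v,L_t,W$ from the start of §5. The following proposition finishes the proof of Theorem A.

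**Proposition 7.** *If $(M,g)$ is a complete Lorentzian surface and the flow $\phi_t$ is not affine, then $\dim W=2$.*

Pass to the universal cover, and choose null vector fields $\xi,\eta$ with $g(\xi,\eta)=1$. For $L\in W$ write
$$L\xi=\beta_L\xi+a_L\eta,\qquad L\eta=b_L\xi+\beta_L\eta.$$
The eigenvalues are $\beta_L\pm\sqrt{a_Lb_L}$. Write $\lambda_L$ for the form $\lambda$ of $L$. By (1),
$$da_L=2\lambda_L(\xi)\,g(\xi,\cdot)\quad\text{wherever }a_L=0, \tag{19}$$
and similarly for $b_L$.

Write $a(t,x)$, $b(t,x)$, $\beta(t,x)$ for the entries of $L_t(x)$. They are analytic in $t$, because $\dim W<\infty$. We have $L_0=\mathrm{Id}$ and $\det L_t>0$, so Lemma 2(b) applies to each $L_t$. Also
$$(\phi_t^*g)(\xi,\xi)=-a(t,\cdot)/(\det L_t)^2.$$
We shall use the following fact twice.

(∗) *If $\partial_ta(0,\cdot)$ vanishes on an open set, then $a(t,\cdot)$ vanishes there for all $t$.*

Indeed, $[v,\xi]$ is then proportional to $\xi$ on that set. So at each of its points $a(t,x)=0$ for small $t$, and hence for all $t$.

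Let $M^\circ$ be the open set where some $L\in W$ has non-real eigenvalues. Equivalently, the values of $W\sigma$ at the point contain a plane whose non-zero elements are all indefinite. So $M^\circ$ and its components are invariant under the flow. By (Q6) and (Q1), $g$ and all $L\in W$ are analytic on $M^\circ$.

**Lemma 8.** *For each component $\Omega$ of $M^\circ$ there is $\delta>0$ such that, for almost every $x\in\Omega$, no $L_t(x)$ with $0<t<\delta$ has a negative eigenvalue.*

*Proof.* For $x\in\Omega$, neither $a(\cdot,x)$ nor $b(\cdot,x)$ vanishes identically. Lift the flow to $\mathbb P(T\Omega)$, and let $\mathcal N$ be the surface of null directions. By (∗) and analyticity, the flow is transverse to $\mathcal N$ almost everywhere on $\mathcal N$.

The orbits that are somewhere tangent to $\mathcal N$ consist of critical values of the flow map $\mathbb R\times\mathcal N\to\mathbb P(T\Omega)$. By the theorems of Sard and Fubini, they meet $\mathcal N$ in a set of measure zero. So for almost every $x$, all zeros of $a(\cdot,x)$ and $b(\cdot,x)$ are simple.

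Near a simple zero $(t_0,x)$, the zero set of $a$ is a graph $t=t(x')$. By Lemma 2(b) and (19), $d_xa=0$ on this graph. So $t(x')\equiv t_0$, and $a(t_0,\cdot)\equiv0$ on $\Omega$ by analyticity. The same argument applies to $b$.

Fix $x_0\in\Omega$, and choose $\delta$ so that $ab(\cdot,x_0)$ has no zero in $(0,\delta)$. Then for almost every $x$, $ab(\cdot,x)$ has no zero there either. So the eigenvalues of $L_t(x)$ are either non-real for all $t\in(0,\delta)$, or real for all such $t$. In the second case they are positive, by continuity from $t=0$. ∎

**Lemma 9.** *If $L\in W$ and $\zeta$ is a real null eigenvector of $L$, then $\lambda_L(\zeta)=0$.*

*Proof.* Suppose this fails, say for $\zeta=\xi(p)$. Then $a(\cdot,p)\not\equiv0$. Otherwise Lemma 2(b) would give $\lambda_{L_t}(\zeta)=0$ for all $t$, and the $L_t$ span $W$. So the functionals $L\mapsto a_L(p)$ and $L\mapsto\lambda_L(\xi(p))$ on $W$ are independent.

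This is an open condition on $p$. By (∗), after moving $p$ slightly and possibly reversing the flow, we may assume $\partial_ta(0,p)>0$. The function $m(t)=\lambda_{L_t}(\xi(p))/a(t,p)$ is analytic and non-constant near $0$. Choose arbitrarily small $t_-<0<t_+$ with $m(t_-)\ne m(t_+)$.

Let $\gamma$ be the geodesic with initial velocity $\xi(p)$. By (2), $a(t,\gamma(s))$ equals $a(t,p)$ times a positive factor independent of $t$. Put $h=\beta/a$, and apply Lemma 2(a) to
$$L_{t_+}/a(t_+,p)-L_{t_-}/a(t_-,p).$$
Its eigenvalue along $\gamma$ is an affine function with slope $m(t_+)-m(t_-)\ne0$. Hence $h(t_+,x)<h(t_-,x)$ on a half-line of $\gamma$. This inequality, and the positivity of $a(t,x)/t$ on $[t_-,t_+]$, persist on a neighbourhood of the half-line.

Let $x$ lie in this neighbourhood. Since $h(t,x)\to+\infty$ as $t\downarrow0$, there is $t\in(0,t_+)$ with $h(t,x)=h(t_-,x)$. Then $L_t\xi$ is a negative multiple of $L_{t_-}\xi$ at $x$. Since $L_tL_{t_-}^{-1}=\phi_{t_-}^*L_{t-t_-}$, the tensor $L_{t-t_-}$ has a negative eigenvalue at $\phi_{t_-}(x)$.

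Its determinant is positive, so its trace is negative. At some intermediate time the trace vanishes, and the eigenvalues are non-real. Thus $\phi_{t_-}(x)$ and $x$ lie in $M^\circ$.

Let $t_\pm\to0$ along a sequence for which the half-lines point in the same direction. They then lie in one component $\Omega$ of $M^\circ$. For every $\delta>0$ we obtain a non-empty open subset of $\Omega$ at each point of which some $L_t$ with $0<t<\delta$ has a negative eigenvalue. This contradicts Lemma 8. ∎

*Proof of Proposition 7.* We first show that if $L\in W$ and $a_L=0$ on an open set, then $\lambda_L=0$ there. By Lemma 2(a), $a_L=0$ on the open set swept out by the complete $\xi$-geodesics through the given set. There $\lambda_L(\xi)=0$ by (19). Since $\nabla_X\xi$ is proportional to $\xi$, differentiation gives $H\xi=0$.

So, in a parallel null frame along one of these geodesics, $\lambda_L(\eta)$ is constant and $\dot b_L=2\lambda_L(\eta)$. If this constant were non-zero, $b_L$ would vanish somewhere. There $\eta$ would be a null eigenvector violating Lemma 9. Hence $\lambda_L=0$. The same statement holds with $b_L$ in place of $a_L$.

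Choose a connected open set $O$ on which some element of $W$ has nowhere vanishing $\lambda$. By Lemma 9 and (19), for every $L\in W$ the differential $da_L$ vanishes wherever $a_L$ does. Applying this to linear combinations shows that each ratio $a_L/a_{L'}$ is locally constant where it is defined. The same holds for the functions $b_L$. After shrinking $O$, the subspaces
$$W_a=\{L\in W:a_L|_O=0\},\qquad W_b=\{L\in W:b_L|_O=0\}$$
therefore have codimension at most one in $W$.

Both lie in the proper subspace $\{L\in W:\lambda_L|_O=0\}$, so both are equal to it. Its elements are then constant multiples of $\mathrm{Id}$ on $O$, and hence on $M$ by (Q1). So $\dim W=2$. ∎

## References

[BKM] A. Bolsinov, A. Konyaev, V. Matveev, *Nijenhuis geometry*, Adv. Math. 394 (2022).

[BM] A. Bolsinov, V. Matveev, *Local normal forms for geodesically equivalent pseudo-Riemannian metrics*, Trans. Amer. Math. Soc. 367 (2015); arXiv:1301.2492.

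[BMP] A. Bolsinov, V. Matveev, G. Pucacco, *Normal forms for pseudo-Riemannian 2-dimensional metrics whose geodesic flows admit integrals quadratic in momenta*, J. Geom. Phys. 59 (2009); arXiv:0803.0289.

[BMR] A. Bolsinov, V. Matveev, S. Rosemann, *Local normal forms for c-projectively equivalent metrics and proof of the Yano–Obata conjecture in arbitrary signature. Proof of the projective Lichnerowicz conjecture for Lorentzian metrics*, Ann. Sci. Éc. Norm. Supér. 54 (2021); arXiv:1510.00275.

[E] M. Eastwood, *Metrisability of three-dimensional projective structures*, arXiv preprint, December 2017.

[EM] M. Eastwood, V. Matveev, *Metric connections in projective differential geometry*, IMA Vol. Math. Appl. 144 (2008).

[KM] V. Kiosak, V. Matveev, *Proof of the projective Lichnerowicz conjecture for pseudo-Riemannian metrics with degree of mobility greater than two*, Comm. Math. Phys. 297 (2010); arXiv:0810.0994.

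[M1] V. Matveev, *Proof of the projective Lichnerowicz–Obata conjecture*, J. Differential Geom. 75 (2007), 459–502.

[M2] V. Matveev, *Pseudo-Riemannian metrics on closed surfaces whose geodesic flows admit nontrivial integrals quadratic in momenta, and proof of the projective Obata conjecture for two-dimensional pseudo-Riemannian metrics*, J. Math. Soc. Japan 64 (2012); arXiv:1002.3934.

[M3] V. Matveev, *On the number of nontrivial projective transformations of closed manifolds*, arXiv:1410.3611.

[MM] V. Matveev, P. Mounoud, *Gallot–Tanno theorem for closed incomplete pseudo-Riemannian manifolds and applications*, Ann. Global Anal. Geom. 38 (2010); arXiv:0909.5344.

[MT] V. Matveev, P. Topalov, *Trajectory equivalence and corresponding integrals*, Regul. Chaotic Dyn. 3 (1998).

[Mo] P. Mounoud, *Projective properties of Lorentzian surfaces*, arXiv:1610.01408.

[PR] A. Parusiński, A. Rainer, *A new proof of Bronshtein's theorem*, J. Hyperbolic Differ. Equ. 12 (2015); arXiv:1309.2150.

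[Z] A. Zeghib, *On discrete projective transformation groups of Riemannian manifolds*, Adv. Math. 297 (2016); arXiv:1304.6812.
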